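\documentclass[leqno,11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\HH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\ft}{\mathfrak t}\newcommand{\fK}{\mathfrak K}
\newcommand{\sD}{\mathsf D}\newcommand{\sN}{\mathsf N}\newcommand{\sa}{\mathsf a}
\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\eps}{\varepsilon}\newcommand{\loc}{\mathrm{loc}}
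\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Compactness for generalized Seiberg--Witten equations\\ with arbitrary representation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a compactness theorem for every generalized Seiberg--Witten equation in dimension three, without the analytic hypothesis of Walpuski and Zhang. Modulo the gauge group, the rescaled spinors satisfy a uniform H\"older bound. They subconverge, without loss of energy, to a Fueter section of the hyperk\"ahler quotient whose singular set is closed and countably $1$--rectifiable. Off this set the connections converge modulo the stabilizer of the limit. They converge smoothly if the limit satisfies an algebraic condition at a single point, and examples show that this condition cannot be omitted. We apply this to flat $G^\C$--connections of any rank and to the ADHM$_{1,k}$ Seiberg--Witten equation for any $k$.
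\end{abstract}

\section{Introduction}

Taubes \cite{Tau} described how stable flat $\mathrm{PSL}_2(\C)$--connections on a $3$--manifold degenerate, and Haydys and Walpuski \cite{HW} did the same for Seiberg--Witten monopoles with multiple spinors. Walpuski and Zhang \cite{WZ} unified these results. Under an analytic hypothesis on the equation, they showed that the connections converge weakly in $W^{1,2}$ away from the nowhere-dense zero set of the limiting spinor. They also verified the hypothesis for the ADHM$_{1,2}$ equation. Parker \cite{Par} improved the convergence to $C^\infty_\loc$ for two spinors and for flat $\mathrm{SL}_2(\C)$--connections; his method does not cover ADHM$_{1,2}$ or more than two spinors \cite[Remark 1.6]{Par}. For groups of higher rank there are results on K\"ahler manifolds \cite{He,Che}, but we know of none on general $3$--manifolds. The hypothesis of \cite{WZ} already fails for flat $\mathrm{SL}_3(\C)$--connections (Example~\ref{ex:closed}). This article proves a compactness theorem which assumes nothing about the group or the representation.

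\subsection{Generalized Seiberg--Witten equations}

We use the framework of \cite[Section 1.1]{WZ}. Fix a compact Lie group $H$, a closed connected normal subgroup $G$ with Lie algebra $\fg$, and a representation of $H$ on a quaternionic Hermitian vector space $S$. Fix also a connected oriented Riemannian $3$--manifold $M$, not necessarily compact, a spin$^H$ structure $\mathfrak s$, and a connection $B$ on its flavor bundle. These determine a spinor bundle $\mathbf S$ with fiber $S$, and a bundle $\mathbf S/G$ with fiber $S/G$.

Only the following local description is needed. A section of $\mathfrak s$ over a ball gives an oriented orthonormal frame $e_1,e_2,e_3$ and turns spinors into $S$--valued functions. Clifford multiplication becomes $\gamma(e_i)=I_i$, where $I_1,I_2,I_3$ are the actions of $i,j,k$. The covariant derivative is $\nabla_A=d+b+A$. Here $A$ is a $\fg$--valued $1$--form, and $b$ is a fixed $1$--form with values in the skew endomorphisms of $S$ that commute with $G$. Gauge transformations take values in $G$. Set $D_A=\sum_iI_i\nabla_{A,e_i}$ and $F_A=dA+\frac12[A\wedge A]$. The moment map $\mu(\phi)=\mu(\phi,\phi)$ is defined by
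\[
 \ip{\mu_i(\phi,\psi)}{\xi}=\tfrac12\ip{I_i\xi\phi}{\psi}\quad\text{for }\xi\in\fg .
\]
We regard it as the $2$--form with $\mu(e_1,e_2)=\mu_3$, and cyclically. The \textbf{blown-up generalized Seiberg--Witten equation} for $(A,\Phi)$ and $\eps>0$ is
\begin{equation}\label{eq:SW}
 D_A\Phi=0\quad\text{and}\quad \eps^2F_A=\mu(\Phi).
\end{equation}
The original equation is the case $\eps=1$. Dividing the spinor of a solution of it by its $L^2$ norm gives a solution of \eqref{eq:SW} with $\eps$ the reciprocal of that norm. The \textbf{energy density} of a solution is
\[
 e=|\nabla_A\Phi|^2+2\eps^{-2}|\mu(\Phi)|^2 .
\]
We write $[\Phi]$ for the section of $\mathbf S/G$ induced by $\Phi$.

\subsection{An unconditional compactness theorem}

\begin{definition}
Let $p\in\mu^{-1}(0)$, and let $\fk\subset\fg$ be the Lie algebra of its stabilizer. Denote by $S^\fk$ the subspace annihilated by $\fk$, and by $S_p$ the orthogonal complement of $S^\fk+\HH\fg p$. We call $p$ \textbf{terminal} if the $\fk$--component $\mu_\fk$ of $\mu$ has no zero in $S_p\setminus\{0\}$.
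\end{definition}

For instance, every point with finite stabilizer is terminal, because $S_p=0$.

\begin{theorem}\label{thm:main}
Let $(A_n,\Phi_n,\eps_n)$ be solutions of \eqref{eq:SW} with $\eps_n\to0$ and $(\Phi_n)$ bounded in $L^2_\loc$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item On every compact set, $[\Phi_n]$ is bounded in $C^{0,\alpha}$ for some $\alpha>0$. It converges locally uniformly to a section $u$ of $\mathbf S/G$ with $\mu(u)=0$.
\item The set $Z$ where the dimension of the stabilizer of $u$ exceeds its minimum is closed and countably $\cH^1$--rectifiable. In particular, its Hausdorff dimension is at most one.
\item Near every point of $M\setminus Z$ there is a smooth pair $(A,\Phi)$ with
\[
 D_A\Phi=0,\quad \mu(\Phi)=0,\quad\text{and}\quad[\Phi]=u
\]
such that, up to gauge transformations, $\Phi_n\to\Phi$ uniformly, and $\nabla_{A_n}\Phi_n\to\nabla_A\Phi$ and $(A_n-A)\Phi\to0$ in $L^2$. Moreover, $e_n\to|\nabla_A\Phi|^2$ in $L^1_\loc(M)$.
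\item If $u(x)$ is terminal for one $x\in M$, then $(A,\Phi)$ can be chosen globally on $M\setminus Z$ and, up to gauge transformations, $(A_n,\Phi_n)\to(A,\Phi)$ in $C^\infty_\loc(M\setminus Z)$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $M$ is closed and $\|\Phi_n\|_{L^2}=1$, then $\|u\|_{L^2}=1$. The examples for which \cite{WZ} verifies its hypothesis are: transversely cut-out $\mu^{-1}(0)\setminus\{0\}$, the adjoint representations of $\SU(2)$ and $\mathrm{SO}(3)$, and the trace-free ADHM$_{1,2}$ representation. In each of them every non-zero point of $\mu^{-1}(0)$ is terminal. Thus $Z\subset u^{-1}(0)$, and (4) gives smooth convergence. This includes the two three-dimensional cases left open in \cite[Remark 1.6]{Par}.
\end{remark}

The next two examples show that the connections need not converge if $u$ is nowhere terminal.

\begin{example}\label{ex:closed}
Let $X$ be a closed Riemann surface of genus at least two. Consider a ray of $\SU(2)$ Higgs bundles on $X$ whose determinant has simple zeros, and let $(A_t,a_t)$ be the corresponding solutions of Hitchin's equation. As $t\to\infty$ the curvature concentrates at these zeros \cite{MSWW}, so $\|F_{A_t}\|_{L^2}\to\infty$. On $M=X\times S^1$ set
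\[
 a=a_t+R\,\mathrm{diag}(i,i,-2i)\,d\vartheta .
\]
Then $A_t+ia$ is a stable flat $\mathrm{SL}_3(\C)$--connection. If $R/\|a_t\|_{L^\infty}\to\infty$, then the limit $u$ of $a/\|a\|_{L^2}$ vanishes nowhere, and $Z=\emptyset$. Hence the conclusion of the theorem of \cite{WZ} is false for $G=\SU(3)$, and so is its hypothesis.
\end{example}

\begin{example}\label{ex:open}
Replace $X$ by the unit disc. Take a smooth solution of Hitchin's equation on $\C$ which is not flat near $0$, such as the fiducial solution of \cite{MSWW}. Pull it back by $t_nP_n$, where $P_n$ is a polynomial whose zeros are simple and $\frac1n$--dense in the disc. If $t_n$ is large enough, then disjoint small neighborhoods of the zeros each contribute a fixed amount to $\int|F_{A_n}|$. Adding a diagonal term as above gives a sequence with $Z=\emptyset$ whose curvature is unbounded in $L^1$ on \emph{every} open set.
\end{example}

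\begin{remark}
One would like $A_n$ to converge outside some set of dimension one even if $u$ is nowhere terminal. Example~\ref{ex:open} disproves this in the generality of Theorem~\ref{thm:main}. For closed $M$ we can neither prove nor disprove it. We also do not bound $\cH^1(Z)$; for harmonic $\mathbf Z_2$ spinors such a bound is due to Zhang \cite{Zha}.
\end{remark}

\subsection{Compactness theorems for flat connections and ADHM monopoles}

In this subsection $M$ is closed. Let $\ft\subset\fg$ be a Cartan subalgebra and $\mathcal W$ the Weyl group. Following \cite{WZ}, we call $A+ia$ a stable flat $G^\C$--connection if $d_Aa=0$, $d_A^*a=0$, and $F_A=\frac12[a\wedge a]$.

\begin{theorem}\label{thm:flat}
Let $G$ be a compact connected Lie group, and let $A_n+ia_n$ be stable flat $G^\C$--connections with $\|a_n\|_{L^2}\to\infty$. Set $\tilde a_n=a_n/\|a_n\|_{L^2}$. After passing to a subsequence, the following hold.
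\begin{enumerate}
\item $[\tilde a_n]$ converges uniformly to a non-zero H\"older section $u$ of $(T^*M\otimes\ft)/\mathcal W$. Outside a closed, countably $\cH^1$--rectifiable set $Z$, it lifts locally to harmonic $\ft$--valued $1$--forms.
\item If there is an $x$ such that no root annihilates $u(x)$, then, up to gauge transformations, $(A_n,\tilde a_n)$ converges in $C^\infty_\loc(M\setminus Z)$, and the limiting connection is flat.
\item Such an $x$ always exists if $G=\SU(3)$ and $b_1(M)=0$.
\end{enumerate}
\end{theorem}

Part (1) is parallel to the theory of harmonic maps into Euclidean buildings \cite{GS,BDM,BD}, which does not address the convergence of the connections.

The ADHM$_{1,k}$ equation has $G=\mathrm U(k)$ and $S=\HH\otimes_\C\C^k\oplus\HH\otimes\mathfrak u(k)$. Its spinor is a pair $(\Psi,\boldsymbol\xi)$, where $\boldsymbol\xi$ is a section of $N\otimes\mathrm{Ad}(\mathfrak s)$ and $N$ is a rank $4$ bundle with Dirac operator $D_B$.

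\begin{theorem}\label{thm:ADHM}
Let $(A_n,\Psi_n,\boldsymbol\xi_n)$ solve the ADHM$_{1,k}$ equation, and suppose that $\eps_n=\|(\Psi_n,\boldsymbol\xi_n)\|_{L^2}^{-1}\to0$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item $[\eps_n(\Psi_n,\boldsymbol\xi_n)]$ converges uniformly to a non-zero H\"older section $u$ of $\mathrm{Sym}^kN$. Outside a closed, countably $\cH^1$--rectifiable set $Z$, it is given locally by $k$ solutions of $D_B\nu=0$.
\item If $u(x)$ consists of $k$ distinct points for one $x$, then, up to gauge transformations, $(A_n,\Psi_n,\eps_n\boldsymbol\xi_n)$ converges in $C^\infty_\loc(M\setminus Z)$ to a limit $(A,\Psi,\boldsymbol\xi)$. The centralizer $\ft$ of $\boldsymbol\xi$ is $A$--parallel, $D_A\Psi=0$, and $F_A=\mu_\ft(\Psi)$.
\item Such an $x$ always exists if $k\le3$ and $\ker D_B=0$.
\end{enumerate}
\end{theorem}

In (2), the spinors $\Psi_n$ are not rescaled. For limits with simple spectrum, this extends to every $k$ the partial confirmation of \cite[Conjecture 5.26]{DW} which \cite{WZ} obtains for $k=2$.

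\paragraph{Methods.}
In \cite{Tau,HW,WZ} the H\"older bound is deduced from a curvature bound. Section~\ref{sec:holder} proves it with no control of the curvature, using invariant functions on $S$. Sections~\ref{sec:slice} and~\ref{sec:sing} split $\Phi$ into parts tangent and normal to a stratum, as is done for harmonic maps into singular spaces \cite{GS,DM}. We study the normal part with Almgren's frequency function, which Taubes \cite{Tau} brought to gauge theory. We average it over shells as in \cite{DS} and differentiate it as in \cite{AN}. The passage from frequency to rectifiability follows \cite{NV,DMSV,Zha}. The $L^2$ curvature bound in Section~\ref{sec:proof} generalizes the treatment of ADHM$_{1,2}$ in \cite{WZ}.

\paragraph{Conventions.}
All estimates take place over a fixed compact set. The constant $c>0$ depends on this set, the data, and the local $L^2$ bound on $\Phi$, but never on $\eps$ or $n$. Further dependencies are indicated by writing $C$. The Laplacian $\Delta$ is non-negative. For a solution we abbreviate $F=F_A$, $\mu=\mu(\Phi)$, and $\nabla=\nabla_A$.

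\section{The Lichnerowicz--Weitzenb\"ock formula}

For a $\fg$--valued $2$--form $\zeta$ set $\Gamma_\phi\zeta=\sum_iI_i\zeta_i\phi$. There is a fixed endomorphism $\fK$ of $\mathbf S$ such that
\[
 D_A^2\phi=\nabla_A^*\nabla_A\phi+\Gamma_\phi F_A+\fK\phi .
\]

\begin{prop}[{\cite[Section 2]{WZ}}]
Every solution of \eqref{eq:SW} satisfies, for all $\xi\in\fg$,
\begin{gather}
 \tfrac12\Delta|\Phi|^2+e=-\ip{\fK\Phi}{\Phi},\label{eq:I1}\\
 \ip{\nabla_1\Phi}{\xi\Phi}=\ip{\nabla_3\mu_2-\nabla_2\mu_3}{\xi}\quad\text{and cyclically},\label{eq:I2}\\
 \nabla^*\nabla\mu+\Gamma_\Phi^*\Gamma_\Phi F=-2\textstyle\sum_i\mu(\nabla_i\Phi)-\Gamma_\Phi^*\fK\Phi,\label{eq:I3}\\
 \tfrac12\Delta e+|\nabla^2\Phi|^2+\eps^2|\nabla F|^2+|\Gamma_\Phi F|^2\le c|F||\nabla\Phi|^2+c(|\nabla\Phi|^2+|\Phi|^2).\label{eq:I4}
\end{gather}
\end{prop}

These do not depend on the hypothesis of \cite{WZ}. The last one follows by adding the formula for $\Delta|\nabla\Phi|^2$ given there to $2\eps^{-2}$ times the formula for $\Delta|\mu|^2$. By \eqref{eq:I1} and the mean value inequality, $|\Phi|\le c$ and $\int e\le c$.

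\subsection{Identities on spheres}

On a small geodesic sphere $\partial B_r=\partial B_r(x)$ define the tangential operator
\[
 \cT\phi=\nabla_{\partial_r}\phi+\gamma(\partial_r)D_A\phi,\quad\text{and set}\quad J(r)=\int_{\partial B_r}\ip{\cT\phi}{\phi}.
\]
A superscript $\top$ denotes restriction of a form to the sphere.

\begin{prop}
For every connection $A$ and every spinor $\phi$,
\begin{gather}
 J(r)=\int_{B_r}|\nabla\phi|^2+2\ip{F_A}{\mu(\phi)}-|D_A\phi|^2+\ip{\fK\phi}{\phi},\label{eq:S1}\\
 r^{-1}J(r)=\int_{\partial B_r}|\nabla^\top\phi|^2+2\ip{F_A^\top}{\mu(\phi)^\top}-|\cT\phi|^2+\mathfrak r,\label{eq:S2}\\
 r\frac{d}{dr}\bigl(r^{-1}J(r)\bigr)=\int_{\partial B_r}2\ip{\nabla_{\partial_r}\phi}{\cT\phi}+2\ip{i_{\partial_r}F_A}{i_{\partial_r}\mu(\phi)}+\mathfrak r',\label{eq:S3}
\end{gather}
with $|\mathfrak r|+|\mathfrak r'|\le c(r|\phi||\nabla\phi|+|\phi|^2)$.
\end{prop}

\begin{proof}
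Integrating $\ip{D_A^2\phi}{\phi}$ by parts gives \eqref{eq:S1}. In an oriented orthonormal frame $e_1,e_2,\partial_r$ we have $\cT=\gamma(e_2)\nabla_1-\gamma(e_1)\nabla_2$, hence
\[
 |\cT\phi|^2=|\nabla^\top\phi|^2+2\ip{\gamma(\partial_r)\nabla_1\phi}{\nabla_2\phi}.
\]
Since $\nabla_{e_j}\partial_r=e_j/r+O(r)$, the exterior derivative of the $1$--form $\ip{\gamma(\partial_r)\phi}{\nabla^\top\phi}$ on the sphere is
\[
 2\ip{\gamma(\partial_r)\nabla_1\phi}{\nabla_2\phi}-2\ip{F_A^\top}{\mu(\phi)^\top}+r^{-1}\ip{\cT\phi}{\phi},
\]
up to an error of the stated size. Its integral vanishes, which is \eqref{eq:S2}. For \eqref{eq:S3}, differentiate \eqref{eq:S1}, subtract \eqref{eq:S2}, and use $|D_A\phi|=|\cT\phi-\nabla_{\partial_r}\phi|$.
\end{proof}

For a solution of \eqref{eq:SW} set
\[
 \sD_x(r)=r^{-1}\int_{B_r(x)}e .
\]
Then $\cT\Phi=\nabla_{\partial_r}\Phi$ and $r^{-1}J(r)=\sD_x(r)+O(r^2)$. Integrating \eqref{eq:S3} recovers the monotonicity formula of \cite{Tau,WZ}:
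\begin{equation}\label{eq:mono}
 \frac2r\int_{B_r\setminus B_{r/4}}|\nabla_{\partial_r}\Phi|^2\le\sD_x(r)-\sD_x(r/4)+cr^2(1+\sD_x(r)).
\end{equation}

\subsection{A trace inequality}

We use the following form of Adams' trace theorem, combined with H\"older's inequality.

\begin{lemma}[\cite{Ada}]\label{lem:adams}
Let $\tau\in(0,1]$, and let $\Omega$ be $B_r$ or $B_r\setminus B_{r/2}$. If $\int_{\Omega\cap B_s(z)}f^2\le\Lambda s^{1+\tau}$ for all balls $B_s(z)$, then
\[
 \int_\Omega f^2v^2\le c(\tau)\Lambda r^\tau\int_\Omega|dv|^2+r^{-2}v^2\quad\text{for all }v\in W^{1,2}(\Omega).
\]
\end{lemma}

\section{H\"older bounds}\label{sec:holder}

\begin{prop}\label{prop:holder}
There are $\alpha\in(0,\frac14]$ and $r_0>0$ such that every solution of \eqref{eq:SW} satisfies $\sD_x(r)\le cr^{2\alpha}$ for $r\le r_0$. In a local trivialization, $d(G\Phi(x),G\Phi(y))\le c\,d(x,y)^\alpha$.
\end{prop}

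The energy in a ball is essentially the boundary integral of $\ip{\nabla_{\partial_r}\Phi}{\Phi}$. By \eqref{eq:mono}, the first factor is small if $\sD_x$ barely decreases. The second factor can be large, so we would like to subtract a constant from it. The next proposition is a gauge-invariant substitute for this.

\subsection{Invariant functions near an orbit}

\begin{prop}\label{prop:inv}
Let $(p_n)$ be a sequence in $S$ with $|\mu(p_n)|$ bounded, and set $\varrho_n=1+d(\cdot,Gp_n)$. After passing to a subsequence, there are $C>0$, numbers $\delta_n\to0$, smooth $G$--invariant functions $h_{n,1},h_{n,2},h_{n,3}$ on $S$, and Borel maps $v_n\colon S\to S$ such that
\[
 |I_i\phi-\nabla h_{n,i}(\phi)-I_iv_n(\phi)|\le\delta_n\bigl(\varrho_n(\phi)^3+|\mu(\phi)|\bigr),
\]
$|v_n|\le C\varrho_n$, and $|h_{n,i}(\phi)|\le C(1+|p_n|^2+|\phi|^2)$.
\end{prop}

The proof needs two lemmas.

\begin{lemma}\label{lem:torus}
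For all $p\in S$ and $g\in G$,
\[
 |\ip{I_ip}{gp}|\le c\bigl(|gp-p|^2+|\mu(p)|\bigr).
\]
\end{lemma}

\begin{proof}
After conjugation, $g$ lies in a fixed maximal torus $T$. Decompose $S=\bigoplus S_a$ so that $\xi\in\mathrm{Lie}(T)$ acts on $S_a$ as $w_a(\xi)I_i$. Let $g$ act on $S_a$ as $\exp(\vartheta_aI_i)$ with $|\vartheta_a|\le\pi$. Then
\[
 \ip{I_ip}{gp}=\sum_a|p_a|^2\sin\vartheta_a,\qquad \sum_a|p_a|^2\vartheta_a^2\le c|gp-p|^2,\qquad \sum_a|p_a|^2w_a(\xi)=-2\ip{\mu_i(p)}{\xi}.
\]
By compactness of $T$ it suffices to treat $g=g_0\exp\xi$ with $g_0$ fixed and $\xi$ small. If $g_0$ acts trivially on $S_a$, then $\vartheta_a=w_a(\xi)$. Otherwise $|\vartheta_a|$ is bounded below. In both cases $|\sin\vartheta_a-w_a(\xi)|\le c\vartheta_a^2$. Multiply by $|p_a|^2$ and sum.
\end{proof}

\begin{lemma}\label{lem:stab}
Let a compact Lie group $G$ with a bi-invariant metric act orthogonally on a Euclidean space $S$, and let $(p_n)$ be a sequence in $S$. After passing to a subsequence and moving each $p_n$ in its orbit, there are a closed subgroup $K$ and numbers $\Lambda_n\to\infty$ with the following property. The orthogonal projection $q_n$ of $p_n$ to $S^K$ satisfies $\sup_n|p_n-q_n|<\infty$ and
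\[
 |gq_n-q_n|\ge\Lambda_n\,d(g,K)\quad\text{for all }g\in G .
\]
\end{lemma}

\begin{proof}
We use induction on the dimension and the number of components of $G$. We may assume $S^G=0$. If a subsequence is bounded, take $K=G$. Otherwise assume $|p_n|\to\infty$ and $p_n/|p_n|\to p$. The stabilizer $G_1$ of $p$ is a proper subgroup. Move $p_n$ to a point of its orbit nearest to $p$; then $p_n\in(\fg p)^\perp$. The induction hypothesis for $G_1$ acting on $(\fg p)^\perp$ gives $K$, $q_n$, and $\Lambda_n$, and $q_n/|p_n|\to p$.

Outside any fixed neighborhood of $G_1$ we have $|gq_n-q_n|\ge C^{-1}|p_n|$ for large $n$. Near $G_1$ write $g=\exp(\xi)g_1$ with $g_1\in G_1$ and $\xi\perp\fg_1$ small. The map $(\xi,v)\mapsto\exp(\xi)v$ on $\fg_1^\perp\times(\fg p)^\perp$ is bi-Lipschitz near $(0,p)$. Hence
\[
 C|gq_n-q_n|\ge|p_n||\xi|+|g_1q_n-q_n|\ge\min\{|p_n|,\Lambda_n\}\,d(g,K).\qedhere
\]
\end{proof}

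\begin{proof}[Proof of Proposition~\ref{prop:inv}]
Apply Lemma~\ref{lem:stab}, drop the index $n$, and set $O=Gq$. The distances to $O$ and to $Gp$ differ by at most $C$. The average of $k(p-q)$ over $k\in K$ vanishes. Therefore
\[
 \mu(q)=\int_K\mu(kp)-\mu(k(p-q))\,dk,\quad\text{and so}\quad|\mu(q)|\le C .
\]

\emph{Near the orbit.} For $\xi\perp\mathrm{Lie}(K)$ we have $|\xi q|\ge\Lambda|\xi|$ and, if $\xi$ is small, $|\exp(\xi)q-q-\xi q|\le c|\xi||\xi q|$. If $d(g,K)$ is not small, then $|gq-q|\ge\Lambda/C$. In both cases
\[
 d(gq-q,T_qO)\le C\Lambda^{-1}|gq-q|^2 .
\]
By \cite[Theorems 4.18 and 4.8]{Fed}, the reach of $O$ is at least $\Lambda/C$. So, for large $n$, the nearest-point projection $\pi$ to $O$ is smooth on $\{d(\cdot,O)<3\Lambda^{1/2}\}$, with $|d\pi|\le2$. Define there
\[
 h_i'(\phi)=\ip{I_i\pi(\phi)}{\phi}.
\]
For a unit vector $\psi$ we can write $d\pi(\psi)=\xi\pi$ with $|\xi|\le2/\Lambda$. Then
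\[
 dh_i'(\psi)-\ip{I_i\pi}{\psi}=\ip{I_i\xi\pi}{\phi}=\ip{\mu_i(\phi)+\mu_i(\pi)-\mu_i(\phi-\pi)}{\xi}.
\]
Consequently,
\begin{equation}\label{eq:near}
 |I_i\phi-\nabla h_i'-I_i(\phi-\pi)|\le C\Lambda^{-1}(\varrho^2+|\mu(\phi)|).
\end{equation}

\emph{Far from the orbit.} For any $\phi\in S$, let $\pi\in O$ be a nearest point, and let $q'\in O$. Then $|q'-\pi|\le2|\phi-q'|$ and $|\phi-\pi|\le|\phi-q'|$. By Lemma~\ref{lem:torus},
\[
 |\ip{I_iq'}{\phi}-\ip{I_i\pi}{\phi}|=|\ip{I_i(q'-\pi)}{\phi-\pi}+\ip{I_iq'}{\pi}|\le C_1(1+|\phi-q'|^2).
\]
Define the invariant, locally Lipschitz function
\[
 h_i''(\phi)=\min_{q'\in O}\ \ip{I_iq'}{\phi}+2C_1|\phi-q'|^2 .
\]
By the preceding inequality, $|h_i''-\ip{I_i\pi}{\phi}|\le C\varrho^2$, and every minimizer satisfies $|\phi-q'|\le C\varrho$. Where $h_i''$ is differentiable, its gradient is $I_iq'+4C_1(\phi-q')$. Thus $|I_i\phi-\nabla h_i''|\le C\varrho$ almost everywhere. Convolution with a radial kernel of small support makes $h''_i$ smooth and preserves invariance and these bounds.

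\emph{Gluing.} Interpolate from $h_i'$ to $h_i''$ on $\{\Lambda^{1/2}\le d(\cdot,O)\le2\Lambda^{1/2}\}$, using a cut-off function of $d(\cdot,O)$ with gradient at most $c\Lambda^{-1/2}$. Set $v=\phi-\pi$ where $d(\phi,O)\le\Lambda^{1/2}$, and $v=0$ elsewhere. In the first region the assertion is \eqref{eq:near}. In the second, the additional error is at most $C\varrho\le C\Lambda^{-1}\varrho^3$.
\end{proof}

\subsection{Energy decay}

\begin{prop}\label{prop:decay}
There are $\theta,\delta,r_0\in(0,\frac14)$ such that the following holds for every solution of \eqref{eq:SW}. If $r\le r_0$ and $\sD_x(r)\ge r^{1/2}$, then
\[
 \sD_x(\theta r)\le\tfrac12\sD_x(r)\quad\text{or}\quad\sD_x(r/4)\le(1-\delta)\sD_x(r).
\]
\end{prop}

\begin{proof}
Rescale $B_r(x)$ to unit radius and divide $\Phi$ by $\sD_x(r)^{1/2}$. This gives a solution with parameter $\tilde\eps=\eps\,r^{-1}\sD_x(r)^{-1/2}$ and
\[
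 \int_{B_1}e=1,\qquad|\Phi|\le cr^{-1/4},\qquad|b|+|\nabla e_i|+|\fK|\le cr .
\]

Suppose $\tilde\eps\ge1$. Then $\|F\|_{L^2(B_1)}\le1$, and \eqref{eq:I4} gives $\Delta(e+1)\le c(1+|F|)(e+1)$. Since $2>\frac32$, Moser iteration bounds $e$ on $B_{1/2}$. Hence $\sD_x(\theta r)\le c\theta^2\sD_x(r)$, which fixes $\theta$.

If the proposition fails, then there is a sequence of rescaled solutions with $r_n\to0$, $\tilde\eps_n\le1$, and $\sD_{x_n}(r_n/4)\ge(1-\frac1n)\sD_{x_n}(r_n)$. By \eqref{eq:mono},
\begin{equation}\label{eq:contra}
 \int_{B_{1/4}}e_n\ge\frac18,\qquad\int_{B_1\setminus B_{1/4}}|\nabla_{\partial_r}\Phi_n|^2\to0,\qquad\int_{B_1}|\mu(\Phi_n)|^2\le1 .
\end{equation}
The distance between $G\Phi_n(y)$ and $G\Phi_n(z)$ is at most the integral of $|\nabla\Phi_n|+|b\Phi_n|$ along the geodesic from $y$ to $z$. The usual proof of the Poincar\'e inequality therefore bounds $\iint d(G\Phi_n(y),G\Phi_n(z))^2$. By Chebyshev's inequality, there is a value $p_n$ of $\Phi_n$ such that $|\mu(p_n)|$ and $\|\varrho_n(\Phi_n)\|_{L^2}$ are bounded. By the Sobolev inequality, $\varrho_n(\Phi_n)$ is bounded in $L^6(B_1)$. Apply Proposition~\ref{prop:inv} to $(p_n)$.

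Let $\chi\in C_0^\infty(B_1)$ be radial and non-negative, with $\chi=1$ on $B_{1/4}$. Set $X_i=e_i\times\nabla\chi$; then $|\mathrm{div}X_i|\le cr_n$. The Dirac equation gives
\[
 \nabla_{\nabla\chi}\Phi_n=\sum_iI_i\nabla_{X_i}\Phi_n .
\]
Since $h_{n,i}$ is $G$--invariant,
\[
 \int\ip{\nabla h_{n,i}(\Phi_n)}{\nabla_{X_i}\Phi_n}=\int-h_{n,i}(\Phi_n)\,\mathrm{div}X_i+\ip{\nabla h_{n,i}(\Phi_n)}{b(X_i)\Phi_n}=O(r_n^{1/2}).
\]
Multiply \eqref{eq:I1} by $\chi$ and integrate. Using the last two displays, and the fact that $\varrho_n(\Phi_n)^3+|\mu(\Phi_n)|$ is bounded in $L^2$, we obtain
\begin{align*}
 \int\chi e_n&=\sum_i\int\ip{I_i\Phi_n-\nabla h_{n,i}(\Phi_n)}{\nabla_{X_i}\Phi_n}+o(1)\\
 &=\sum_i\int\ip{I_iv_n(\Phi_n)}{\nabla_{X_i}\Phi_n}+o(1)
 =-\int\ip{v_n(\Phi_n)}{\nabla_{\nabla\chi}\Phi_n}+o(1).
\end{align*}
The right-hand side tends to zero by the second statement of \eqref{eq:contra}. This contradicts the first.
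\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holder}]
Choose $\alpha\le\frac14$ with $\theta^{2\alpha}\ge\frac12$ and $4^{-2\alpha}\ge1-\delta$. Starting from $r_0$, set $r_{j+1}=\theta r_j$ or $r_{j+1}=r_j/4$ according to the alternative in Proposition~\ref{prop:decay}. If $\sD_x(r_j)<r_j^{1/2}$, set $r_{j+1}=r_j/4$. Since $\sD_x(s)\le(r/s)\sD_x(r)$ for $s\le r$, induction gives the bound at the radii $r_j$, and hence at all radii. The H\"older bound follows from Morrey's lemma applied to the functions $d(G\Phi(\cdot),Gp)$, $p\in S$.
\end{proof}

\section{The equation in a slice}\label{sec:slice}

From now on, $(A_n,\Phi_n,\eps_n)$ is as in Theorem~\ref{thm:main}; we often drop the index $n$. By Proposition~\ref{prop:holder} and the Arzel\`a--Ascoli theorem, we may assume that $[\Phi_n]$ converges locally uniformly to a section $u$. Since $\int|\mu(\Phi_n)|^2\le c\eps_n^2$, we have $\mu(u)=0$. This proves Theorem~\ref{thm:main}(1).

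It follows that $\mu(\Phi_n)\to0$ locally uniformly. Pairing \eqref{eq:I3} with $\chi^2\mu$, for a cut-off function $\chi$, then shows that, locally,
\begin{equation}\label{eq:small}
 \|\mu\|_{L^\infty}+\|\nabla\mu\|_{L^2}+\eps^{-1}\|\Gamma_\Phi\mu\|_{L^2}\to0 .
\end{equation}
Set $f=1+|\nabla\Phi|$. By Proposition~\ref{prop:holder},
\begin{equation}\label{eq:morrey}
 \int_{B_s}f^2\le cs^{1+2\alpha}.
\end{equation}

\subsection{The slice gauge}

Fix $x_0\in M$ and $p\in u(x_0)$. Let $G_p$ be the stabilizer of $p$ and $\fk$ its Lie algebra. Decompose orthogonally
\[
 S=S_0\oplus S_1\quad\text{and}\quad\fg=\fk\oplus\fl\oplus\fm,
\]
where $S_0=S^\fk$ and $\fl$ is the centralizer of $\fk$ in $\fk^\perp$. Both $S_0$ and $S_1$ are preserved by $\HH$, $b$, $G_p$, and $\fl$, while $\fm S_0\subset S_1$. Since $\mu(p)=0$, the subspaces $\fg p$, $I_1\fg p$, $I_2\fg p$, $I_3\fg p$ are mutually orthogonal. In particular, $\Gamma_\phi$ is uniformly injective on $\fk^\perp$--valued forms for $\phi$ near $p$.

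For small $\eta>0$ let $\Sigma$ be the set of points
\[
 \varphi+W\quad\text{with}\quad\varphi=p+V,\quad V\in S_0\cap(\fl p)^\perp,\quad W\in S_1\cap(\fm\varphi)^\perp,\quad|V|,|W|<\eta .
\]
This is a $G_p$--invariant submanifold with $T_p\Sigma=(\fg p)^\perp$, so it is a slice. The stabilizer of $\varphi+W$ has dimension at most $\dim\fk$, with equality if and only if $W=0$.

Let $U$ be a ball around $x_0$ of sufficiently small radius $R\le\eta$. For large $n$ we have $\Phi_n(U)\subset G\Sigma$. Since $U$ is contractible, there is a gauge in which $\Phi_n(U)\subset\Sigma$. In this gauge write
\[
 \Phi=\varphi+W\quad\text{and}\quad A=A'+a,\qquad a=a_\fl+a_\fm,
\]
with $A'$ the $\fk$--component. Denote by $\nabla'$ and $D'$ the operators associated with $A'$. Define the $\fl$--valued $1$--form $\sa=\sa(V)$ by the condition $(d+b+\sa)\varphi\perp\fl\varphi$. It is affine in $dV$, with coefficients smooth in $(x,V)$. Since $dV\perp\fl p$, it satisfies $|\sa|\le c(1+\eta|dV|)$. Below, $c$ may depend on $p$ but not on $\eta$ or $R$.

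\begin{prop}\label{prop:slice}
If $\eta$ and $R$ are small, then
\begin{gather}
 |a|+|dV|+|\nabla'W|\le cf\le c^2(1+|dV|+|\nabla'W|+|\nabla\mu|),\label{eq:f}\\
 |a_\fm|+|a_\fl-\sa|+|D'W|+|D_\sa\varphi|\le c(f|W|+|\nabla\mu|),\label{eq:DW}\\
 \mu_\fk(\Phi)=\mu_\fk(W),\qquad|F_{A'}-\eps^{-2}\mu_\fk(W)|\le cf^2 .\label{eq:FW}
\end{gather}
Moreover, for every $\chi\in C_0^\infty(U)$,
\begin{equation}\label{eq:cacc}
 \int\chi^2\bigl(|\nabla'W|^2+f^2|W|^2+\eps^{-2}|\mu_\fk|^2\bigr)\le c\int|d\chi|^2|W|^2+\chi^2|\nabla\mu|^2 .
\end{equation}
\end{prop}

\begin{proof}
The form $(d+A')\Phi$ is tangent to $\Sigma$, and $a\Phi$ is uniformly transverse to it. This gives the first inequality of \eqref{eq:f}. Next,
\[
 \nabla\Phi=\bigl((d+b)\varphi+a_\fl\varphi\bigr)+\bigl(\nabla'W+a_\fm\varphi\bigr)+aW,
\]
where the first bracket lies in $S_0$ and the second in $S_1$. Pair this with $\xi\varphi=\xi\Phi-\xi W$ for a unit vector $\xi\in\fk^\perp$. By \eqref{eq:I2}, the left-hand side becomes $O(|\nabla\mu|+f|W|)$. Taking $\xi\in\fl$ gives the bound on $a_\fl-\sa$. For $\xi\in\fm$, differentiating $W\perp\fm\varphi$ yields
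\[
 \ip{\nabla'W}{\xi\varphi}=-\ip{W}{\xi(d+b)\varphi},
\]
and this gives the bound on $a_\fm$. The $S_1$-- and $S_0$--components of $D_A\Phi=0$ now give the bounds on $D'W$ and $D_\sa\varphi$. The second inequality of \eqref{eq:f} follows, after absorbing $cf|W|$.

Since $\fk\varphi=0$, we have $\mu_\fk(\Phi)=\mu_\fk(W)$. The $\fk$--component of $F$ is $F_{A'}+\frac12[a\wedge a]_\fk$. This proves \eqref{eq:FW}.

The Lichnerowicz--Weitzenb\"ock formula for $A'$ and $\chi W$, together with \eqref{eq:DW} and \eqref{eq:FW}, gives
\[
 \int|\nabla'(\chi W)|^2+2\eps^{-2}\chi^2|\mu_\fk|^2\le c\int|d\chi|^2|W|^2+\chi^2|\nabla\mu|^2+f^2|\chi W|^2 .
\]
By \eqref{eq:morrey}, Lemma~\ref{lem:adams}, and Kato's inequality, the integral of the last term is at most $cR^{2\alpha}\int|\nabla'(\chi W)|^2$. Absorbing it proves \eqref{eq:cacc}.
\end{proof}

\subsection{Terminal points}

\begin{prop}\label{prop:terminal}
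If $p$ is terminal and $\eta$ is small, then $|W|^2\le c|\mu(\varphi+W)|$ on $\Sigma$.
\end{prop}

\begin{proof}
Write $W=W'+W''$ according to $S_1=S_p\oplus\HH\fm p$. For $\xi\in\fm$ we have $\ip{\xi\varphi}{W}=0$ and
\begin{equation}\label{eq:massive}
 \ip{I_i\xi\varphi}{W}=\ip{\mu_i(\varphi+W)-\mu_i(W)}{\xi}.
\end{equation}
Hence $|W''|\le c(|\mu|+\eta|W|)$. Since $p$ is terminal and $\mu_\fk=\mu_\fk(W')+\mu_\fk(W'')$,
\[
 |W'|^2\le c|\mu_\fk(W')|\le c(|\mu|+|W''|^2).
\]
Add the two estimates and absorb $c\eta^2|W|^2$.
\end{proof}

\section{The singular set}\label{sec:sing}

We keep the notation of Section~\ref{sec:slice}. The function $|W|$ on $\Sigma$ extends to an invariant Lipschitz function on $G\Sigma$. So $|W_n|$ converges uniformly to a function $w\in C^{0,\alpha}(U)$. Let $Z_U$ be the set of zeros of $w$ near which $w$ does not vanish identically.

\begin{prop}\label{prop:rect}
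$Z_U$ is countably $\cH^1$--rectifiable.
\end{prop}

\subsection{The frequency function}

For $y\in U$ set $r_y=d(y,\cdot)$, $\Omega_r=B_r(y)\setminus B_{r/2}(y)$, and $(\phi,\psi)_r=\int_{\Omega_r}r_y^{-3}\ip\phi\psi$. With $\cT$ formed from $A_n'$, set
\[
 X_n=r_y\nabla'_{\partial_r}W_n,\qquad Y_n=r_y\cT W_n,\qquad m_n(r)=\|W_n\|_r^2,\qquad q_n(r)=(Y_n,W_n)_r,
\]
and
\[
 \sN_n=\frac{q_n}{m_n},\qquad P_n=\frac{\|X_n-\sN_nW_n\|_r^2+\|Y_n-\sN_nW_n\|_r^2}{m_n}.
\]
Pass to a subsequence along which the tensors $\ip{\gamma(\cdot)W_n}{\nabla'W_n}$ converge weakly in $L^2$; this does not change $w$. Then, for every $y$, the functions $m_n$ and $q_n$ converge locally uniformly in $r$. Denote the limits by $m$ and $q$, and set $\sN=q/m$ where $m>0$.

\begin{prop}\label{prop:freq}
For every $y\in Z_U$ there is a $C$ such that the following hold for $0<s<r\le1/C$. We have $m(r)>0$ and $\alpha/2\le\sN(r)\le C$. If $s\ge r/2$, then $C^{-1}\le m(s)/m(r)\le C$. Finally,
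\begin{equation}\label{eq:pinch}
 \limsup_{n\to\infty}\frac12\int_s^rP_n(t)\frac{dt}t\le\sN(r)-\sN(s)+C(r^\alpha-s^\alpha).
\end{equation}
\end{prop}

The Morrey bound \eqref{eq:morrey} on the potential $f$ in \eqref{eq:DW} is too weak for the usual argument. The additional input is that $f$ is close to an $L^{12}$ function wherever $w$ is small.

\begin{proof}
Rescale a ball $B_{r_*}(y)$ to unit radius and replace $f$ by $r_*f$. The estimates of Section~\ref{sec:slice} persist with the same constants, and \eqref{eq:morrey} gains a factor $r_*^{2\alpha}$. We take $r_*$ small. Below, $o(1)$ denotes a term which tends to zero as $n\to\infty$, uniformly on compact intervals of radii on which $m>0$. By \eqref{eq:FW} and \eqref{eq:small}, each curvature term in \eqref{eq:S1}--\eqref{eq:S3} for $(A',W)$ is at least $-cf^2|\mu|$, and $\int f^2|\mu|=o(1)$.

\emph{Step 1: Choice of a starting radius.}
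Set $h(r)=\|w\|_{L^2(B_r)}$ and $\kappa=\alpha/(1+2\alpha)$. Since $y\in Z_U$, we have $h(\frac12)>0$ and $h(1)\le cr_*^\alpha$. Define $\rho_0=1$ and $\rho_{j+1}=\rho_j-h(\rho_j)^{\kappa/4}$. As long as $h$ at least halves at each step, the sum of the steps is less than $\frac12$. This cannot go on forever, because $h(\frac12)>0$. So there is a $\rho\le1$ such that
\[
 h:=h(\rho),\quad\sigma:=h^{\kappa/4},\quad r_1:=\rho-\sigma\qquad\text{satisfy}\qquad r_1\ge\tfrac12\quad\text{and}\quad h(r_1)\ge h/2 .
\]

By Lemma~\ref{lem:adams} and the Poincar\'e inequality, $\int_{B_s}f^2|W|^2$ is at most a small multiple of $\int_{B_s}|\nabla'W|^2+s^{-1}\int_{\partial B_s}|W|^2$. Insert this and \eqref{eq:DW} into \eqref{eq:S1}, use the Poincar\'e inequality again, and integrate over $s\in[r/2,r]$. This gives
\[
 r^{-3}\int_{B_r}|W_n|^2\le c\bigl(q_n(r)+m_n(r)\bigr)+o(1).
\]
In particular, $\sN_n\ge-1$ for large $n$. By \eqref{eq:cacc}, $|q(r_1)|\le c\sigma^{-1}h\,m(r_1)^{1/2}$. Since also $m(r_1)\le ch^2$, we get $h^2\le c\sigma^{-1}h\,m(r_1)^{1/2}$. Hence
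\begin{equation}\label{eq:start}
 m(r_1)>0\quad\text{and}\quad\sN(r_1)\le c\sigma^{-2}.
\end{equation}

\emph{Step 2: Splitting the potential.}
Let $D_0=\sum_iI_i\partial_i$ be the constant coefficient Dirac operator in coordinates adapted to the frame. By \eqref{eq:DW} and the bound on $\sa$,
\[
 |D_0V|\le c\eta|dV|+c+c(f|W|+|\nabla\mu|).
\]
Let $\chi$ equal $1$ on $B_{r_1}$, with support in $B_{\rho-\sigma/2}$ and $|d\chi|\le c/\sigma$. Then we can write
\[
 D_0(\chi V)=L\,d(\chi V)+k_1+k_2
\]
with $L$ measurable, $|L|\le c\eta$, $\|k_1\|_{L^{12}}\le c/\sigma$, and $|k_2|\le c\chi(f|W|+|\nabla\mu|)$. By \eqref{eq:cacc}, $\|k_2\|_{L^2}\le ch/\sigma$ for large $n$. The Calder\'on--Zygmund operator $\mathcal R=d\,D_0^{-1}$ is bounded on $L^2(\R^3)$ and on $L^{12}(\R^3)$. For small $\eta$, the operator $1-\mathcal RL$ is therefore invertible on both, and
\[
 d(\chi V)=(1-\mathcal RL)^{-1}\mathcal R(k_1+k_2).
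\]
Together with \eqref{eq:f} and \eqref{eq:cacc}, this shows that on $B_{r_1}$
\[
 f\le f_1+f_2\quad\text{with}\quad\|f_1\|_{L^{12}}\le c/\sigma\quad\text{and}\quad\|f_2\|_{L^2}\le ch/\sigma .
\]
We may replace $f_2$ by $\min\{f,f_2\}$. Interpolation with \eqref{eq:morrey} then gives
\[
 \int_{B_s(z)\cap B_{r_1}}f_2^2\le c\,\zeta\,s^{1+\alpha}\quad\text{with}\quad\zeta=(h/\sigma)^{2\kappa}.
\]
Note that $\zeta\sigma^{-4}=h^{\kappa-\kappa^2/2}$ is as small as we wish.

\emph{Step 3: The differential inequality.}
Let $r\le r_1$. In this step we drop the index $n$, and a dot denotes $r\,d/dr$. Set
\[
 \cE=\|X-Y\|_r^2/m=\|r_yD'W\|_r^2/m\quad\text{and}\quad\cG^2=1+\|r_y\nabla'W\|_r^2/m .
\]
Integrating \eqref{eq:S2} over $[r/2,r]$ gives $\|r_y\nabla'^\top W\|_r^2\le\|Y\|_r^2+q+cr^2m\cG+o(1)$. Therefore
\begin{equation}\label{eq:G}
 \cG^2\le c(1+\sN^2+P)+o(1).
\end{equation}
By differentiating $m$, and by \eqref{eq:S3},
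\[
 \dot m=2(X,W)_r+O(r^2m)\quad\text{and}\quad\dot q\ge2(X,Y)_r-cr^2m\cG-o(1).
\]
Since $(W,Y-\sN W)_r=0$,
\[
 2(X,Y-\sN W)_r=2(X-\sN W,Y-\sN W)_r=m(P-\cE).
\]
It follows that
\begin{equation}\label{eq:ODE0}
 \dot\sN\ge P-\cE-cr^2\cG-o(1)\quad\text{and}\quad|\dot m/m-2\sN|\le2\cE^{1/2}+cr^2 .
\end{equation}

By \eqref{eq:DW}, $m\cE\le cr^{-1}\int_{\Omega_r}(f_1^2+f_2^2)|W|^2+o(1)$. For $f_1$ we use H\"older's inequality and the Gagliardo--Nirenberg inequality $\|W\|_{L^{12/5}(\Omega_r)}^2\le cr^{5/2}m\cG^{1/2}$. For $f_2$ we use Lemma~\ref{lem:adams}. The result is
\begin{equation}\label{eq:E}
 \cE\le c\sigma^{-2}r^{3/2}\cG^{1/2}+c\zeta r^\alpha\cG^2+o(1)\le cr^\alpha(\sigma^{-4}+\cG+\zeta\cG^2)+o(1).
\end{equation}
As $\zeta$ is small, \eqref{eq:G}, \eqref{eq:ODE0}, and \eqref{eq:E} combine to give
\begin{equation}\label{eq:ODE}
 \dot\sN\ge\tfrac12P-cr^\alpha\bigl(\sigma^{-4}+|\sN|+\zeta\sN^2\bigr)-o(1).
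\end{equation}

\emph{Step 4: Integration.}
Suppose that $m>0$ on $[s,r_1]$, and let $n$ be large. Follow \eqref{eq:ODE} inwards from $r_1$. As long as $\sN_n\le1/\zeta$, the quadratic term is at most $|\sN_n|$. Gr\"onwall's inequality and \eqref{eq:start} then give $\sN_n\le c\sigma^{-4}$, which is less than $1/\zeta$. So $-1\le\sN_n\le c\sigma^{-4}$ on all of $[s,r_1]$.

Now allow constants to depend on $\sigma$, but not on $s$. Then \eqref{eq:ODE} gives \eqref{eq:pinch}, and in particular $\limsup_n\int_s^{r_1}P_n\,dt/t\le C$. By \eqref{eq:E}, $\cE\le Cr^\alpha(1+P_n)+o(1)$. The second part of \eqref{eq:ODE0} and the Cauchy--Schwarz inequality yield
\[
 \Bigl|\log\frac{m(r)}{m(s)}-2\int_s^r\sN(t)\frac{dt}t\Bigr|\le Cr^{\alpha/2}\quad\text{for }s\le r\le r_1 .
\]
Hence $m(s)\ge C^{-1}s^{C}$, so $m$ cannot vanish in $(0,r_1]$. The same formula gives the doubling bound. By \eqref{eq:pinch}, the limit $\sN(0+)$ exists. Since $m(r)\le cr^{2\alpha}$, it is at least $\alpha$. Scaling back finishes the proof.
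\end{proof}

\subsection{Proof of Proposition~\ref{prop:rect}}

Use normal coordinates on $U$. For a finite measure $\nu$ set
\[
 \beta_\nu(x,r)^2=r^{-3}\inf_L\int_{B_r(x)}d(y,L)^2\,d\nu(y),
\]
the infimum being over all lines. We use two published results.
\begin{enumerate}
\item[(a)] \cite[Theorem 3.4]{NV} There are $\delta_0,\Lambda_0>0$ with the following property. Let $B_s(y_j)\subset B_{2t}(x)$ be disjoint balls and $\nu=s\sum_j\delta_{y_j}$. If $\int_{B_r}\int_0^r\beta_\nu(y,\tau)^2\frac{d\tau}\tau\,d\nu(y)\le\delta_0r$ for all balls $B_r\subset B_{2t}(x)$, then $\nu(B_t(x))\le\Lambda_0t$.
\item[(b)] \cite{AT} Let $E$ be a Borel set with $\cH^1(E)<\infty$, and $\nu=\cH^1|_E$. If $\int_0^1\beta_\nu(y,\tau)^2\frac{d\tau}\tau<\infty$ for $\nu$--almost every $y$, then $E$ is countably $\cH^1$--rectifiable.
\end{enumerate}

Fix an integer $k$, and consider the points $y$ at which Proposition~\ref{prop:freq} holds with $C=k$. From now on $C$ depends on $k$. The function $\tilde\sN_y(r)=\sN_y(r)+2kr^\alpha$ is increasing. Set
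\[
 \omega_y(r)=\tilde\sN_y(64r)-\tilde\sN_y(r)\ge r^\alpha/C .
\]
Let $\delta=\delta(k)$ be small. Then $Z_U$ is a countable union of Borel sets $E$ of the following kind. There are $k$ and $r_E\le1/k$ such that each $y\in E$ is as above, $\tilde\sN_y(r_E)-\tilde\sN_y(0+)\le\delta(k)$, and $\mathrm{diam}\,E\le10^{-4}r_E$. It suffices to treat one such $E$. We claim that, for every finite measure $\nu$ on $E$, every $x\in E$, and $r\le r_E/100$,
\begin{equation}\label{eq:beta}
 \beta_\nu(x,r)^2\le Cr^{-1}\int_{B_r(x)}\omega_y(r)\,d\nu(y).
\end{equation}

Let $\|\cdot\|$ be the $L^2$ norm on $\mathcal A=B_{16r}(x)\setminus B_{4r}(x)$, and let $z$ be the variable on $\mathcal A$. By doubling, $\|w\|^2$ is comparable to $r^3m_y(r)$ for all $y\in E\cap B_r(x)$. By doubling, \eqref{eq:cacc}, \eqref{eq:DW}, and Lemma~\ref{lem:adams},
\begin{equation}\label{eq:ann}
 \limsup_n r\|\nabla'W_n\|\le C\|w\|\quad\text{and}\quad\limsup_n r\|D'W_n\|\le Cr^\alpha\|w\| .
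\end{equation}
The radial vector field $r_y\partial_r$ centered at $y$ equals $z-y+O(r^2)$. Also $|\sN_y(t)-\sN_y(r)|\le3\omega_y(r)$ for $t\in[r,64r]$. So \eqref{eq:pinch} gives
\begin{equation}\label{eq:hom}
 \limsup_n\|\nabla'_{z-y}W_n-\sN_y(r)W_n\|^2\le C\omega_y(r)\|w\|^2 .
\end{equation}

Let $\bar y$ be the barycenter of $\nu|_{B_r(x)}$. Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of the form $v\mapsto\int_{B_r(x)}\ip{y-\bar y}{v}^2d\nu$, with orthonormal eigenvectors $v_j$. Then $r^3\beta_\nu(x,r)^2\le2\lambda_2$, and we may assume $\lambda_2>0$. Integrate the expression inside the norm in \eqref{eq:hom} against $\ip{y-\bar y}{v_j}\,d\nu(y)$. The result has the form $-\lambda_j(\nabla'_{v_j}W_n+\ell_jW_n)$ with $\ell_j\in\R$ independent of $n$. By the Cauchy--Schwarz inequality,
\[
 \lambda_2\,\varsigma^2\le Cr^2\int_{B_r(x)}\omega_y(r)\,d\nu,\quad\text{where}\quad\varsigma^2=\limsup_n\frac{r^2}{\|w\|^2}\sum_{j=1,2}\|\nabla'_{v_j}W_n+\ell_jW_n\|^2 .
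\]
So \eqref{eq:beta} follows from $\varsigma\ge1/C$, which we now prove.

Assume $\varsigma\le1$. Then $r|\ell_j|\le C$ by \eqref{eq:ann}. Let $v$ be the unit normal to $v_1,v_2$ for the metric at $x$. Let $\ell$ be the constant covector with $\ell(v_j)=\ell_j$ for $j=1,2$ and $\ell(v)=0$. The Dirac operator expresses $\nabla'_vW_n$ through $D'W_n$ and the derivatives along $v_1,v_2$. Up to errors controlled by $\varsigma$ and \eqref{eq:ann}, it is therefore a skew endomorphism applied to $W_n$. Pairing with $W_n/|W_n|$ gives
\[
 \limsup_n r\bigl\|d|W_n|+|W_n|\ell\bigr\|\le C(\varsigma+r^\alpha)\|w\| .
\]
Comparing with \eqref{eq:hom} for $y=x$, we find
\[
 \bigl\|(\sN_x(r)+\ell(z-x))\,w\bigr\|\le C(\varsigma+\delta^{1/2})\|w\| .
\]
Recall that $\sN_x(r)\ge\alpha/2$. For $\tau\le\alpha/4$, the set in $\mathcal A$ where the affine factor has absolute value at most $\tau$ thus has measure at most $C\tau r^3$. By \eqref{eq:ann}, $\|w\|_{L^6(\mathcal A)}\le Cr^{-1}\|w\|$. So this set contributes at most $C\tau^{2/3}\|w\|^2$ to $\|w\|^2$. Choosing $\tau$ small shows that the left-hand side is at least $\|w\|/C$. If $\delta$ is small, then $\varsigma\ge1/C$, and \eqref{eq:beta} is proved.

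We have $\int_0^r\omega_y(\tau)\,d\tau/\tau\le c\delta$. By \eqref{eq:beta} and Fubini's theorem,
\begin{equation}\label{eq:fub}
 \int_{B_r}\int_s^r\beta_\nu(y,\tau)^2\frac{d\tau}\tau\,d\nu(y)\le C\delta\,\Lambda^2r
\end{equation}
whenever $\nu(B_\tau)\le\Lambda\tau$ for all balls of radius $\tau\in[s,2r]$.

Let $\nu=s\sum_j\delta_{y_j}$ for a $2s$--separated set $\{y_j\}\subset E$. Then $\beta_\nu(y_j,\tau)=0$ for $\tau\le s$. We show by induction that $\nu(B_t)\le\Lambda_0t$ for all balls of radius $t\in[s,10^{-3}r_E]$. After enlarging $\Lambda_0$, this is clear for $t\le10s$. If it holds for radii up to $t/2$, then $\nu(B_\tau)\le c\Lambda_0\tau$ for $\tau\in[s,4t]$. For small $\delta$, \eqref{eq:fub} and (a), applied to $\nu|_{B_t}$, give the bound for $t$.

Taking maximal separated sets and letting $s\to0$ gives $\cH^1(E\cap B_t)\le ct$. So \eqref{eq:fub} applies to $\nu=\cH^1|_E$ with $s=0$, and (b) shows that $E$ is rectifiable. \qed

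\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Part (1) was proved in Section~\ref{sec:slice}.

\subsection{The set $Z$ and convergence modulo the stabilizer}\label{sec:mod}

Let $\mathrm d(x)$ be the dimension of the stabilizer of $u(x)$. Let $Z'$ be the closed set of points near which $\mathrm d$ is not constant. On a ball $U$ as in Section~\ref{sec:slice} we have $\mathrm d\le\mathrm d(x_0)$, with equality exactly where $w=0$. Hence, for each $j$, the set $Z'\cap\{\mathrm d=j\}$ is covered by countably many sets $Z_U$. By Proposition~\ref{prop:rect}, $Z'$ is countably $\cH^1$--rectifiable. So $M\setminus Z'$ is dense and connected, and $\mathrm d$ is constant on it. By upper semi-continuity this constant is the minimum of $\mathrm d$, and $Z'=Z$. This proves (2).

Let $x_0\notin Z$, so that $w=0$ on $U$. By \eqref{eq:small}, \eqref{eq:cacc}, and \eqref{eq:DW}, the quantities
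\[
 \nabla'W_n,\qquad f|W_n|,\qquad\eps_n^{-1}\mu_\fk,\qquad a_\fm,\qquad a_\fl-\sa(V_n),\qquad D_{\sa(V_n)}\varphi_n
\]
tend to zero in $L^2_\loc(U)$. So does $\eps_n^{-1}\mu$, by \eqref{eq:small} and because
\begin{equation}\label{eq:Fsplit}
 |\mu|\le c\bigl(|\mu_\fk|+|\Gamma_\Phi\mu|\bigr).
\end{equation}
By \eqref{eq:f} and \eqref{eq:morrey}, a subsequence of $(V_n)$ converges uniformly and weakly in $W^{1,2}$ to some $V\in C^{0,\alpha}$. We have
\[
 D_{\sa(V)}\varphi=\sum_iL_i(x,V)\partial_iV+L_0(x,V)
\]
with smooth coefficients and $|L_i-I_i|\le c\eta$ for $i=1,2,3$. The limit solves $D_{\sa(V)}\varphi=0$, so it is smooth by Schauder theory. Moreover, $\sum_iL_i(x,V_n)\partial_i(V_n-V)\to0$ in $L^2_\loc$. The elliptic estimate for $D_0$ then gives $V_n\to V$ strongly in $W^{1,2}_\loc$.

Set $\Phi=p+V$ and $A=\sa(V)$. Since $A_n'\Phi=0$, the local assertions of (3) follow, and $e_n\to|\nabla_A\Phi|^2$ in $L^1_\loc(U)$. A diagonal argument over a countable cover gives one subsequence for all of $M\setminus Z$. Each compact subset of $Z$ is covered by finitely many balls with $\sum_jr_j^{1+2\alpha}$ arbitrarily small. By Proposition~\ref{prop:holder}, these balls carry arbitrarily little energy, uniformly in $n$. This proves (3).

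\subsection{$L^2$ bounds on the curvature}

Suppose that $u$ is terminal at some point. By Proposition~\ref{prop:terminal}, $w$ vanishes near that point, so it is not in $Z$. Near any $x_0\notin Z$, the section $u$ is represented by points $\varphi\in\Sigma\cap S_0$. These have the same $\fk$, and $S_\varphi\cong S_1/(\HH\otimes\fm)$ as quaternionic representations of $\fk$. So being terminal is a locally constant property on the connected set $M\setminus Z$. It therefore holds everywhere on $M\setminus Z$.

Fix $x_0\notin Z$ and set $\Theta=W/\eps$. By \eqref{eq:FW}, Proposition~\ref{prop:terminal}, and \eqref{eq:Fsplit},
\[
 F_\fk=\mu_\fk(\Theta),\qquad|\Theta|^2\le c|F|,\qquad|F|\le c(|F_\fk|+|\Gamma_\Phi F|).
\]
Let $\chi\in C_0^\infty(U)$, allow $C$ to depend on $\chi$, and set
\[
 \mathcal I=\int\chi^4\bigl(|\nabla^2\Phi|^2+\eps^2|\nabla F|^2+|\Gamma_\Phi F|^2\bigr).
\]
Apply \eqref{eq:cacc} to $\chi^2$ and divide by $\eps^2$. This gives
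\[
 \int\chi^4(|F|^2+|\nabla'\Theta|^2)\le c\mathcal I+c\int\chi^2|d\chi|^2|F| .
\]
By Young's inequality, the left-hand side is at most $c\mathcal I+C$. Lemma~\ref{lem:adams} with $v=\chi^2f$ gives $\int\chi^4f^4\le cR^{2\alpha}\mathcal I+C$. Hence, by \eqref{eq:I4},
\[
 \mathcal I\le c\int\chi^4|F|f^2+C\le c(\mathcal I+C)^{1/2}(R^{2\alpha}\mathcal I+C)^{1/2}+C .
\]
For small $R$ this bounds $\mathcal I$. Thus $F$, $\eps\nabla F$, $\nabla^2\Phi$, and $\nabla'\Theta$ are bounded in $L^2_\loc(U)$. By the Sobolev inequality, $f$ and $\Theta$ are bounded in $L^6_\loc$. So $\nabla_A\Theta=\nabla'\Theta+a\Theta$ is bounded in $L^2_\loc$ as well.

\subsection{Higher derivatives}\label{sec:higher}

Extend $W$ and the orthogonal projection $\Pi\colon\fg\to\fk$ equivariantly from $\Sigma$ to $G\Sigma$. Then $\Theta=W(\Phi)/\eps$ makes sense in every gauge, and $\Pi F=\Pi\mu(\Theta)$.

The proof of Proposition~\ref{prop:slice} expresses $a$ and $dV$ as affine functions of $\nabla\Phi$. It expresses $D'W$ as a linear function of $\nabla\mu$, $W\otimes\nabla\Phi$, and $W$. The coefficients are smooth on $U\times\Sigma$ and $G_p$--equivariant, so they extend to $U\times G\Sigma$. Hence, in every gauge, $D_A\Theta$ is a linear function of $\eps\nabla F$, $\Theta\otimes\nabla\Phi$, and $\Theta$, with coefficients smooth in $(x,\Phi)$ and independent of $\eps$.

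Shrink $U$ and use Uhlenbeck's gauge \cite{Uhl}, in which $d^*A=0$ and $A$ is bounded in $W^{1,2}$. By the previous subsection,
\[
 \Xi=(A,\ d\Phi,\ \Theta,\ \eps F)
\]
is bounded in $W^{1,2}_\loc$. Let $\mathsf q(\Xi)$ denote any polynomial of degree at most two in $\Xi$ with coefficients smooth in $(x,\Phi)$ and independent of $\eps$. Set $Q=\Gamma_\Phi^*\Gamma_\Phi+\Pi$; this is uniformly positive definite. Add $\Pi F=\Pi\mu(\Theta)$ to \eqref{eq:I3}, and write $\eps^2F=\mu(\Phi)$ in the lower order terms. With $\Delta$ acting on components, we obtain
\begin{gather}
 (\eps^2\Delta+Q)F=\mathsf q(\Xi),\label{eq:B1}\\
 (d+d^*)A=F+\mathsf q(\Xi),\qquad\Delta\Phi=-\Gamma_\Phi F+\mathsf q(\Xi),\qquad\sum_iI_ie_i(\Theta)=L\,d(\eps F)+\mathsf q(\Xi),\label{eq:B2}
\end{gather}
where $L$ is smooth in $(x,\Phi)$.

For $s\ge2$, $\eps\le1$, and compactly supported $v$,
\begin{equation}\label{eq:res}
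 \|v\|_{L^s}+\eps\|dv\|_{L^s}\le C\|(\eps^2\Delta+Q)v\|_{L^s}.
\end{equation}
Indeed, pairing with $|v|^{s-2}v$ bounds $\|v\|_{L^s}$, and hence $\eps^2\|\Delta v\|_{L^s}$. The Calder\'on--Zygmund inequality and interpolation then bound the second term.

Suppose that $\Xi$ is bounded in $L^{2s}_\loc$. Apply \eqref{eq:res} to $\chi F$. The commutator is $\eps^2[\Delta,\chi]F=[\Delta,\chi]\mu(\Phi)$, which is bounded in $L^s$. So $F$ and $d(\eps F)$ are bounded in $L^s_\loc$, and by \eqref{eq:B2} $\Xi$ is bounded in $W^{1,s}_\loc$. Starting from $L^6$, we obtain bounds in $W^{1,3}_\loc$ and then in $W^{1,4}_\loc$.

Suppose that $\Xi$ is bounded in $W^{k,4}_\loc$ with $k\ge1$. Then so is $\mathsf q(\Xi)$. Apply \eqref{eq:res} to $\chi\partial^kF$. The term $\eps^2[\Delta,\chi\partial^k]F$ involves at most $k+1$ derivatives of $\mu(\Phi)$. The term $[Q,\partial^k]F$ involves $Q\in C^k$ and $F\in W^{k-1,4}$. Both are bounded in $L^4$. By \eqref{eq:B2}, $\Xi$ is bounded in $W^{k+1,4}_\loc$.

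Thus $A$, $\Phi$, and $\Theta$ are bounded in $C^k_\loc$ for every $k$. Patching the local gauges as in \cite[Section 4.4]{DK} proves (4). \qed

\begin{remark}\label{rmk:limit}
Along a subsequence, $\Theta_n$ converges smoothly to a limit $\Theta$ with $\Pi F_A=\Pi\mu(\Theta)$. Dividing \eqref{eq:massive} by $\eps_n$ shows that $\Theta$ takes values in $S_\Phi$. In the slice gauge $|\nabla_{A_n}\Pi|\le c|a_\fm|$, so $\Pi$ is $A$--parallel in the limit. If $\fk$ is a Cartan subalgebra, then it is its own normalizer, and hence $F_A=\Pi F_A=\mu_\fk(\Theta)$.
\end{remark}

\section{Proofs of Theorems~\ref{thm:flat} and~\ref{thm:ADHM}}

Stable flat connections solve \eqref{eq:SW} for $S=\fg\otimes\HH$, with $\Phi=a$ \cite[Section 1.1]{WZ}. For this representation $\mu^{-1}(0)$ consists of the commuting quadruples, so $\mu^{-1}(0)/G=(\ft\otimes\HH)/\mathcal W$. For the ADHM$_{1,k}$ representation, $\mu(\Psi,\boldsymbol\xi)=0$ forces $\Psi=0$ \cite[Proposition D.4]{DW}, so $\mu^{-1}(0)/G=\mathrm{Sym}^k\HH$.

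In both cases $\fk$ contains a Cartan subalgebra $\ft$. Therefore $\fl=0$ and $S_0\subset\ft\otimes\HH$. The local limits of Section~\ref{sec:mod} thus have $A=0$, and $\Phi$ is an ordinary $\ft$--valued harmonic $1$--form or spinor. This proves part (1) of both theorems.

The condition in part (2) says that $\fk=\ft$. For the adjoint representation this gives $S_p=0$. So $p$ is terminal, and $F_A=0$ by Remark~\ref{rmk:limit}. For the ADHM$_{1,k}$ representation it gives $S_p=\HH\otimes_\C\C^k$. There $\mu_\ft$ is the direct sum of $k$ copies of the classical Seiberg--Witten moment map, which vanishes only at $0$. So $p$ is terminal. The first summand of $S$ is $G$--invariant and lies in $S_1$. Hence the first component of $\Theta_n$ is the unrescaled spinor $\Psi_n$. Part (2) now follows from Section~\ref{sec:higher} and Remark~\ref{rmk:limit}.

Suppose that no $x$ as in part (2) exists, and that $G=\SU(3)$ or $k\le3$. On the connected set $M\setminus Z$ the multiplicities of the eigenvalues of $u$ are constant, and they are $(2)$, $(3)$, or $(2,1)$. Distinct eigenvalues then have distinct multiplicities, so each eigenvalue is single-valued. It is a bounded solution of $(d+d^*)\nu=0$, respectively $D_B\nu=0$, on $M\setminus Z$. Since $\cH^2(Z)=0$, there are cut-off functions vanishing near $Z$ which converge to $1$ in $W^{1,1}$. So each eigenvalue is a weak, hence smooth, solution on $M$. It vanishes because $b_1(M)=0$, respectively $\ker D_B=0$. This contradicts $\|u\|_{L^2}=1$ and proves part (3). \qed

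\end{document}
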